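\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}

\title[Isoperimetric regions in $\Sp^{m+1}\times\R^{n+1}$]
{Ball-shaped, singular and cylindrical isoperimetric regions in
$\Sp^{m+1}\times\R^{n+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the isoperimetric problem in $\Sp^{m+1}\times\R^{n+1}$ for every
$m\ge1$ and all sufficiently large $n$. For each volume the solution is unique
up to isometry. As the volume grows, it changes from a topological ball to a
topological cylinder and finally to a round cylinder. At the volume where the
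topology changes, its boundary has a conical singular point. Hence
isoperimetric regions in symmetric spaces need not be smooth.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
A set of finite perimeter in a Riemannian manifold $M$ is called an
isoperimetric region if no set of the same volume has smaller perimeter. Its
boundary is a smooth hypersurface of constant mean curvature away from a closed
singular set of dimension at most $\dim M-8$ (see \cite{Mo,R}). This paper
deals with the product
\[
M=\Sp^{m+1}\times\R^{n+1}
\]
of a unit sphere and a Euclidean space. We call $\Sp^{m+1}\times B^{n+1}(R)$
the cylinder of radius $R$. The following is known.
\begin{itemize}
\item The case $n=0$ was treated by Pedrosa \cite{P}, and the case $m=0$ by
Pedrosa and Ritor\'e \cite{PR}. In both cases the relevant ordinary
differential equation has a first integral.
\item Isoperimetric regions of large volume are cylinders, by work of Gonzalo
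\cite{G} and of Ritor\'e and Vernadakis \cite{RV}.
\item For $m,n\ge1$, Petean and Ruiz \cite{PRu} studied invariant
hypersurfaces of constant mean curvature in order to compute the isoperimetric
profile. Their candidates are cylinders and invariant topological balls.
\end{itemize}
To our knowledge, the problem has not been solved for any pair $m,n\ge1$.

A second question concerns the singular set. Singular isoperimetric regions
were first constructed by Niu \cite{N}, and examples with non-zero mean
curvature were recently found by Marshall-Stevens and Niu \cite{MN}. In these
works the metric is built for the purpose. In the homogeneous spaces where we
know of a solution (see for instance \cite{dLEN,HH,Ka,P,V}), all isoperimetric
regions are smooth. It is natural to ask whether this holds in every
homogeneous space, or at least in every symmetric space. We solve the first
problem for large $n$, and the solution answers the second question
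negatively.

\begin{theorem}\label{thm1}
For each integer $m\ge1$ there is an $n_0(m)$ such that the following holds
for $n\ge n_0(m)$. For every $V>0$, the isoperimetric region $\Omega_V$ of
volume $V$ in $\Sp^{m+1}\times\R^{n+1}$ is unique up to isometries and null
sets, and it is $O(m+1)\times O(n+1)$-invariant. Let $V_2$ be the volume of the
cylinder of radius $\sqrt{n/(m+1)}$. There is a $V_1\in(0,V_2)$ such that
\begin{enumerate}
\item for $V<V_1$, $\Omega_V$ is smooth and diffeomorphic to a ball;
\item for $V=V_1$, $\partial\Omega_V$ has exactly one singular point, with
tangent cone
$\{(\xi,y)\in\R^{m+1}\times\R^{n+1}:n|\xi|^2=m|y|^2\}$;
\item for $V_1<V<V_2$, $\Omega_V$ is smooth and diffeomorphic to
$\Sp^{m+1}\times B^{n+1}$, but it is not a cylinder;
\item for $V\ge V_2$, $\Omega_V$ is a cylinder.
\end{enumerate}
\end{theorem}

\noindent
The same singularity occurs in compact symmetric spaces.

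\begin{theorem}\label{thm2}
For $m\ge1$, $n\ge n_0(m)$ and all large $l$, the manifold
$\Sp^{m+1}\times(\R/l\mathbb Z)^{n+1}$ has an isoperimetric region with
singular boundary.
\end{theorem}

\begin{remark}
Some restriction on the dimension is necessary, since there are no singular
points when $\dim M\le7$. We do not compute $n_0(m)$, and we do not treat
small $n$.
\end{remark}

\noindent
The method is taken from the construction of $\lambda$-hypersurfaces by Cheng,
Lai and Wei \cite{CLW}. They control a profile curve through the differentiated
equation, divide the shooting parameters into open types, and obtain special
solutions on the border between two types. Here the shooting parameter is the
mean curvature. We show that the border can be crossed in one direction only,
which turns their existence argument into a uniqueness argument. The singular
region then appears between the open families of balls and of tubes.

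Several other ideas are borrowed. The equivariant reduction follows Hsiang
\cite{H}. Counting zeros of the linearized equation is modelled on uniqueness
proofs for ground states such as \cite{Kw}. Nested families were used for
isoperimetric uniqueness in \cite{dLEN}. The logarithmic Sobolev limit in
Section \ref{seccyl} is in the spirit of \cite{Be}. A change of topology
through a cone was proposed by Kol \cite{Ko} for the analogous transition
between black holes and black strings.

\section{Preliminaries}

\noindent
Fix $o\in\Sp^{m+1}$. For $(z,y)\in M$ put $x=\operatorname{dist}(z,o)$ and
$r=|y|$. The orbit space of $O(m+1)\times O(n+1)$ is the half strip
$[0,\pi]\times[0,\infty)$. A curve $(x(s),r(s))$, parametrized by arc length,
generates a hypersurface with constant mean curvature $H$ (the sum of the
principal curvatures) if and only if
\begin{equation}\label{ode}
\dot x=\cos\theta,\qquad \dot r=-\sin\theta,\qquad
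\dot\theta=H-m\cot x\,\sin\theta-\frac nr\cos\theta .
\end{equation}
Here the outward normal is $(\sin\theta,\cos\theta)$. We write
\begin{gather*}
S=\sin\theta,\qquad C=\cos\theta,\qquad \kappa=\dot\theta,\qquad k=\frac Cr,\\
a=m\cot x,\qquad p=\frac m{\sin^2x},\qquad q=\frac n{r^2},\qquad
w=r^n\sin^mx ,
\end{gather*}
so that $H=\kappa+aS+nk$. A prime denotes $d/dx$ along the curve. In
particular $S'=\kappa$. From \eqref{ode} we get
\begin{equation}\label{flux}
(S\sin^mx)'=(H-nk)\sin^mx,\qquad \frac{d}{dr}(r^nC)=r^n(H-aS),
\end{equation}
and, by differentiation,
\begin{equation}\label{wk}
\frac{d}{ds}(w\kappa)=w(p-q)SC .
\end{equation}
Uniqueness for \eqref{ode} gives the following fact.
\begin{itemize}
\item[$(*)$] If $\theta\in\{0,\pi/2\}$ and $\kappa=0$ at an interior point of
the half strip, then the solution is a horizontal or a vertical line.
\end{itemize}

For $\sigma>0$, let $e(\sigma)=(\sigma,0)$ if $\sigma\le\pi$, and
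$e(\sigma)=(\pi,\sigma-\pi)$ if $\sigma\ge\pi$.

\begin{definition}
A profile is a solution $\gamma(s)$, $0<s<T$, of \eqref{ode} with
$0<\theta<\pi/2$ which runs from a point $(0,\delta)$ to a point $e(\sigma)$.
It is called a ball, cone or tube profile according as $\sigma<\pi$,
$\sigma=\pi$ or $\sigma>\pi$.
\end{definition}

\noindent
A profile is the graph of a decreasing function $r(x)$ on $(0,x_0)$, where
$x_0=\min\{\sigma,\pi\}$. We extend $r$ by zero to $[0,\pi]$ and put
$\Omega_\gamma=\{|y|<r(x)\}$.

\begin{lemma}\label{sides}
For each $H$ and each boundary point of the half strip other than a corner,
exactly one solution meets the boundary perpendicularly at that point. It
generates a smooth hypersurface and depends smoothly on the point and on $H$.
Any solution with $0<\theta<\pi/2$ which tends to the point coincides with it.
On a profile,
\begin{itemize}
\item $(m+1)\kappa=H-n/\delta>0$ at $s=0$;
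\item $(n+1)\kappa=(n+1)k=H-a>0$ at the end of a ball profile;
\item $(m+1)\kappa=H-n/r<0$ at the end of a tube profile.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{flux}, a solution of either kind which tends to $(0,\delta)$
satisfies
\[
S(x)=\frac1{\sin^mx}\int_0^x\Big(H-\frac{n\sqrt{1-S^2}}r\Big)\sin^mt\,dt,
\qquad r(x)=\delta-\int_0^x\frac{S\,dt}{\sqrt{1-S^2}} .
\]
In particular $S=O(x)$. On a short interval this is the fixed point equation of
a contraction depending smoothly on $(\delta,H)$. The hypersurface is $C^2$,
hence smooth. The other two sides are treated in the same way, using the second
identity in \eqref{flux} on $\{r=0\}$. The values of $\kappa$ follow from the
integral equations. If such a value were zero, the solution would be a line by
uniqueness. The signs follow from $0<\theta<\pi/2$.
\end{proof}

\noindent
On invariant functions, the Jacobi operator is
\[
Lf=\frac1w\frac d{ds}(w\dot f)+Uf,\qquad U=\kappa^2+pS^2+qC^2 .
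\]
A normal variation with speed $f$ changes the mean curvature at the rate $-Lf$.
We say that $f$ is regular at a smooth end of the curve if it defines a $C^2$
function on the hypersurface there. By \eqref{wk}, $LS=pS$ and $LC=qC$. Also
$\frac d{ds}(w\dot x)=w(a-HS)$ and $\frac d{ds}(w\dot r)=w(n/r-HC)$. Hence, for
any function $Y(r)$,
\begin{equation}\label{LY}
L(YC)=C\big(Y_{rr}S^2+Y_r(n/r-HC)+qY\big)+2Y_r\kappa S^2 .
\end{equation}

\begin{lemma}\label{pair}
Let $g_1=xS$, $g_2=rC$ and $M_i=Lg_i$. Then
\begin{gather*}
M_1=(a+px)S-HS^2+2\kappa C^2,\qquad M_2=2nk-HC^2+2\kappa S^2,\\
M_1+M_2=H+(px-a)S,\qquad M_2'=2S\,(nk^2+pS^2+3\kappa^2).
\end{gather*}
\end{lemma}

\begin{proof}
The first line follows from the identities above, and the sum from
$H=\kappa+aS+nk$. We have
\begin{equation}\label{kk}
C^2k'=Sk(k-\kappa),\qquad \kappa'=pS-a\kappa-nk' .
\end{equation}
Therefore $M_2'=2S\big(nk(k-\kappa)+H\kappa+pS^2-a\kappa S+2\kappa^2\big)$,
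which is the last formula.
\end{proof}

\noindent
We now reduce the isoperimetric problem to profiles. Since $M$ is homogeneous,
isoperimetric regions exist for all volumes and are bounded \cite{R}. We also
use Schwarz symmetrization in either factor (see \cite{BCF,MHH,R}). Replacing
all slices by concentric geodesic balls of the same volume does not increase
the perimeter, and it strictly decreases the perimeter unless almost every
slice is a geodesic ball. Empty and full slices count as balls.

\begin{lemma}\label{reduce}
For each $V>0$, some isoperimetric region of volume $V$ is a cylinder or a set
$\Omega_\gamma$. If only one isoperimetric region $\Omega_V$ of volume $V$ has
this form, then every isoperimetric region of volume $V$ is congruent to
$\Omega_V$.
\end{lemma}

\begin{proof}
A mirror is the fixed set of a reflection of one factor. Suppose that a mirror
bisects an isoperimetric region. Then the two sets obtained by doubling its
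halves are isoperimetric. The halves have the same trace on the mirror, since
otherwise one double would have smaller perimeter.

By the intermediate value theorem, we can bisect and double successively in
$n+1$ mutually orthogonal mirrors of $\R^{n+1}$ and in $m+1$ mutually
orthogonal mirrors of $\Sp^{m+1}$. We may assume that these meet in $\{0\}$ and
in $\{\pm o\}$. Let $\Omega$ be any isoperimetric region with all these
symmetries. Almost all of its Euclidean slices are balls, necessarily centered
at $0$, so $\Omega=\{|y|<f(z)\}$. Almost all of the sets $\{f>t\}$ are caps
centered at $\pm o$. They are nested, so we may assume that all are centered at
$o$.

Thus $\partial\Omega$ projects to a bounded monotone curve. Over the open half
strip, the tangent cones are products of $\R^{m+n}$ with minimizing cones in
the plane, so they are flat. Hence the curve is smooth there and solves
\eqref{ode} with $0\le\theta\le\pi/2$. By $(*)$ it is horizontal or a profile.

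For the second assertion we use downward induction on the number of mirrors.
Suppose that both doubles of a region are congruent to $\Omega_V$. A copy of
$\Omega_V$ is determined by its center, which is a point of $M$, or a point of
$\R^{n+1}$ in the case of a cylinder. If the copy is symmetric in a mirror, its
center is fixed by the reflection and is determined by the trace on the mirror.
So the two doubles coincide, and the region equals both of them.
\end{proof}

\section{The shape of a profile}

\noindent
Our estimates come from a maximum principle for the differentiated equation.

\begin{lemma}\label{mono}
On every profile, $\kappa\le k$ and $k$ is non-decreasing.
\end{lemma}

\begin{proof}
Put
\[
N=\frac{k(k-\kappa)}{C^2},\qquad E=\frac1{\sin^2x}-\frac{\kappa\cot x}S,\qquad
\kappa_1=S\cot x .
\]
By \eqref{kk}, $k'=SN$ and $\kappa'=S(mE-nN)$. So we have to prove $N\ge0$.
Another differentiation gives
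\begin{align}
\frac{C^2}SN'&=\big((n+2)k+\kappa\big)N-mkE,\label{Neq}\\
SE'&=2\kappa+n\kappa_1N-\big((m+2)\kappa_1+\kappa\big)E.\label{Eeq}
\end{align}

Suppose first that $\kappa>k$ at a point with $x\ge\pi/2$. At any such point
$E>0>N$, so $(\kappa-k)'>0$. Hence, up to the end, $\kappa-k$ is positive and
increasing, $k$ decreases and $S$ increases. For ball and tube profiles this
contradicts Lemma \ref{sides}. For a cone profile, $S'=H-nk-aS$ is then not
integrable near $x=\pi$, which contradicts $S\le1$.

It remains to consider the compact arc on which $x\le\min\{x_0,\pi/2\}$. On it,
$N$ and $E$ are smooth functions of $s$. Indeed, by parity,
$S-\kappa\sin x\cos x=O(x^3)$ at $x=0$, and $k-\kappa=O(r^2)$ at the end of a
ball profile. Let $N_0$ and $E_0$ be the minima of $N$ and $E$ on this arc, and
suppose that $N_0<0$.

At a point where $N=N_0$ we have $\kappa\ge k>0$. The right side of \eqref{Neq}
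is non-negative there. It vanishes at an interior point and at the end of a
ball profile, while a minimum at $x=0$ is a limit of points with $N'\ge0$. It
follows that
\[
mE_0<nN_0<0 .
\]
At a point where $E=E_0$ we therefore have $x<\pi/2$, $\kappa>0$ and
$\kappa_1>0$. The right side of \eqref{Eeq} is non-positive there, by the same
reasoning with the two ends interchanged. This gives $nN_0<mE_0$, a
contradiction.
\end{proof}

\begin{corollary}\label{basic}
On every profile the following hold.
\begin{enumerate}
\item $k\ge1/\delta$ and $n<H\delta\le n+m+1$.
\item $\delta^2-x^2\le r^2\le\delta^2$ and $r|r'|\le x$. In particular,
$\delta\le\sigma$ if $\sigma\le\pi$.
\item $-(m+1)S/\sin x\le H-nk\le(m+1)S/x$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1). This follows from $0<\kappa(0)\le k(0)=1/\delta$.

(2). We have $r^2+(rr')^2=k^{-2}\le\delta^2$. Hence
$(\sqrt{\delta^2-r^2})'\le1$, and so $r|r'|\le\sqrt{\delta^2-r^2}\le x$.

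(3). The function $h=H-nk$ is non-increasing. The upper bound follows from
\eqref{flux} and $\int_0^x\sin^mt\,dt\ge x\sin^mx/(m+1)$. For the lower bound
assume $h(x)<0$. By \eqref{flux},
\[
S\sin^mx\ge\sin^mx_0+|h(x)|\int_x^{x_0}\sin^mt\,dt
\ge\sin^mx_0+|h(x)|\frac{\sin^{m+1}x-\sin^{m+1}x_0}{m+1}.
\]
This is the claim if $x_0=\pi$. If $x_0<\pi$, we use in addition that
$|h(x)|\le-h(x_0)<-a(x_0)\le m/\sin x_0$.
\end{proof}

\begin{lemma}\label{corner}
Let $\xi=\pi-x$. For every $H$ there is a solution which tends to $(\pi,0)$
and for which $r/\xi$ and $\tan\theta$ are smooth functions of $(\xi,H)$ up to
$\xi=0$, where both equal $\sqrt{n/m}$. Every cone profile coincides with this
solution. Along it, every solution of $Lu=0$ satisfies $wu=o(\xi)$ and
$w\dot u=o(1)$ as $\xi\to0$.
\end{lemma}

\begin{proof}
With $\rho=r/\xi$ and $\tau=\log\xi$, the system \eqref{ode} becomes
\[
\xi_\tau=\xi,\qquad\rho_\tau=\tan\theta-\rho,\qquad
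\theta_\tau=\frac n\rho-m\,\xi\cot\xi\,\tan\theta-\frac{H\xi}{\cos\theta}.
\]
This system is smooth up to $\xi=0$. Its restriction to
$\{\xi=0,\ \rho>0,\ 0<\theta<\pi/2\}$ has divergence $-1-m/C^2<0$. The only
equilibrium is $\rho=\tan\theta=\sqrt{n/m}$. The planar Jacobian determinant
there is $2m/C^2>0$, so it is a sink of the planar system. In the full system
it has a one-dimensional unstable manifold, which is a graph over $\xi$
depending smoothly on $H$. This is the required solution.

Now take a cone profile and put $Z=rr_\xi/\xi=S/(k\xi)$. Since $\kappa\le k$, we
have $(n+1)k\ge mS\cot\xi$, so $Z$ is bounded above near $\xi=0$. Then
$r=O(\xi)$ and $k^{-2}=r^2+Z^2\xi^2\to0$. By Corollary \ref{basic}(3), $Z$ is
also bounded away from zero. Hence $\rho$ and $\tan\theta=Z/\rho$ stay in a
compact subset of $(0,\infty)$.

The $\alpha$-limit set of the trajectory thus consists of relatively compact
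complete orbits of the planar system. By Bendixson's criterion and the
Poincar\'e--Bendixson theorem, each of these has the sink in its own
$\alpha$-limit set, and therefore equals the sink. So the profile lies on the
unstable manifold.

Finally, $Lu=0$ has a regular singular point at $\xi=0$. The indicial equation
for $\xi^{-j}$ is $j^2-(m+n-1)j+m+n=0$. Both roots have real part less than
$m+n-1$, while $w=O(\xi^{m+n})$.
\end{proof}

\noindent
From here to the end of Section \ref{secpert} we assume
\begin{equation}\label{large}
H\ge H_0:=\sqrt{\lambda_0n}.
\end{equation}
Here $\lambda_0>m+1$ is a large constant depending only on $m$, and $n$ is
large in terms of $m$ and $\lambda_0$. By Corollary \ref{basic}(1),
\[
nk^2\ge\omega:=n/\delta^2\ge\lambda_0/4 .
\]
So $\omega$ and $H$ may be taken larger than any given constant depending only
on $m$. The letter $c$ denotes such constants.

\begin{lemma}\label{drop}
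If $x_0>\pi/2$, then $\kappa>k/2$ for $1/2\le x\le1$. Consequently
\[
\int_0^1S\,dx\ge\frac1{16\delta},\qquad r(1)\le\delta-\frac1{16\delta},\qquad
\delta>\frac14 ,
\]
and $Hr\le n(1-\eta)$ for $x\ge1$, where $\eta=1/(32\delta^2)$.
\end{lemma}

\begin{proof}
At points with $1/2\le x\le\pi/2$ and $\kappa\le k/2$, we have $nN\ge\omega/2$.
Hence
\[
S''+aS'=\kappa'+a\kappa=(p-nN)S\le-\omega S/4 .
\]
In particular $\kappa'<0\le k'$ where $\kappa=k/2$. So if $\kappa\le k/2$
somewhere in $[1/2,1]$, this persists up to $x=\pi/2$. Then $S$ is positive and
satisfies $S''+aS'+\omega S/4\le0$ on $[1,\pi/2]$. For large $\omega$ this
contradicts Sturm's comparison theorem.

Thus $S\ge(x-1/2)/(2\delta)$ on $[1/2,1]$. The remaining claims follow from
$r'\le-S$, $r(1)>0$ and $H\delta/n\le1+(m+1)/(\omega\delta^2)$.
\end{proof}

\noindent
The next lemma says that the part of a profile beyond the equator is strictly
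stable, however close it comes to the corner.

\begin{lemma}\label{tail}
Let $x_0>\pi/2$, $A=80/\eta$ and $G=r^{-A}C$. Then $LG\le-\omega G$ for
$x\ge\pi/2$.
\end{lemma}

\begin{proof}
Put $\vartheta=-\kappa/(nk)$ and $J=\vartheta S^2$. For $x\ge\pi/2$ we have
$(1-\vartheta)nk=H+mS|\cot x|$ and $|\cot x|\ge1/\sin x-1$. Since $H\ge2m$,
Corollary \ref{basic}(3) gives
\begin{equation}\label{half}
(1-\vartheta)nk\ge\frac H2+\frac{mS}{\sin x}\ge\frac{nk}2 .
\end{equation}
So $\vartheta\le1/2$.

We claim that $J<2/5$. At a point where $J\ge2/5$ we have
$2/5\le\vartheta\le1/2$ and $S^2/C^2\ge4$. Moreover $a\kappa\ge0$ and
$k'/k\ge S\vartheta nk/C^2$, and \eqref{half} gives
$pS^2\le(1-\vartheta)^2n^2k^2$. By \eqref{kk},
\[
\frac{J'}J=\frac{1-\vartheta}\vartheta\,\frac{k'}k
-\frac{pS-a\kappa}{\vartheta nk}-\frac{2\vartheta nk}S .
\]
Hence
\[
\frac S{nk}\frac{J'}J\ge(1-\vartheta)\frac{S^2}{C^2}
-\frac{(1-\vartheta)^2}\vartheta-2\vartheta\ge2-\frac9{10}-1>0 .
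\]
So $J\ge2/5$ persists up to the end. But by Lemmas \ref{sides} and
\ref{corner}, the limit of $J$ is negative for a ball profile and zero for a
cone or tube profile. This proves the claim.

Let $D=1-HCr/n$. By Lemma \ref{drop}, $D\ge\eta$ and $D\ge1-C\ge S^2/2$. If
$J>0$, then $H\le(1-\vartheta)nk$ gives
\[
D\ge1-(1-\vartheta)C^2=S^2+\vartheta-J\ge2\sqrt J-J\ge(\sqrt{10}-1)J .
\]
Thus $D-2J\ge D/20$, whatever the sign of $J$. By \eqref{LY},
\[
\frac{r^2LG}{AnG}=\frac{A+1}nS^2+\frac1A-(D-2J)
\le\Big(\frac{2(A+1)}n+\frac1{80}-\frac1{20}\Big)D .
\]
Since $A/n=2560/\omega$, the right side is at most $-D/40\le-2/A$. Hence
$LG\le-2nG/r^2\le-\omega G$.
\end{proof}

\section{A classification of $H$ and the behavior of a profile under
perturbation}\label{secpert}

\noindent
We first study the linearized equation along a profile. Integrals containing
$w$ are taken with respect to $s$. For an interval $I$ put
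$Q_I(f)=\int_I(\dot f^2-Uf^2)w$. If $\phi>0$ on $I$, integration by parts
gives
\begin{equation}\label{gs}
Q_I(f)\ge\Big[\frac{w\dot\phi}\phi f^2\Big]_{\partial I}
-\int_I\frac{L\phi}\phi f^2w .
\end{equation}
A test function is a Lipschitz function, not identically zero, which vanishes
near $T$ in the case of a cone profile. By Lemma \ref{pair}, $M_2$ is strictly
increasing. It is positive, because $M_2(0)=2n/\delta-H>0$.

\begin{lemma}\label{robin}
There is an $s_1\in(0,T)$ such that, on $[0,s_1]$, $\kappa>0$ and $M_1$
decreases strictly to $M_1(s_1)=0$. For every test function $f$ on $[s_1,T]$,
\begin{equation}\label{rob}
Q_{[s_1,T]}(f)+\frac{w\dot g_1}{g_1}f^2\Big|_{s_1}>0 .
\end{equation}
\end{lemma}

\begin{proof}
For $x\le3\pi/4$, Corollary \ref{basic}(3) gives $\kappa\le cS/x$. In this range
also $0\le px-a\le cx$ and $(px-a)'\le c$. Lemma \ref{pair} then yields
\[
M_1'\le(c-2\omega)S\le-\omega S\qquad(x\le3\pi/4).
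\]
Moreover $0<M_1(0)=2(m+1)\kappa(0)\le2(m+1)/\delta$.

If $x_0\le\pi/2$, then $M_1(T)\le c/x_0-H<0$, because $x_0\ge\delta$ and
$H>n/\delta$. If $x_0>\pi/2$, then Lemma \ref{drop} and $g_1'\le cS$ give
\begin{equation}\label{mid}
M_1\le-\frac\omega2\int_0^xS\,dx\le-\frac\omega c\,g_1
\qquad(1\le x\le3\pi/4).
\end{equation}
So $s_1$ exists, and $x(s_1)<1$ in the second case.

For $x\le\pi/2$ the function $p-q$ is decreasing. By \eqref{wk}, $w\kappa$ first
increases and then decreases. It is positive near $s=0$. It is also positive
near $s=T$ in the first case and at $x=1$ in the second. Hence $\kappa>0$ on
$[0,s_1]$.

Fix smooth functions $\chi_1(x),\chi_2(x)$ with $\chi_1^2+\chi_2^2=1$,
$\chi_2=0$ for $x\le\pi/2$ and $\chi_1=0$ for $x\ge3\pi/4$. The standard
localization formula reads
\[
Q(f)=Q(\chi_1f)+Q(\chi_2f)-\int(\dot\chi_1^2+\dot\chi_2^2)f^2w .
\]
Assume that $f$ vanishes near $T$. Apply \eqref{gs} to $\chi_1f$ with
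$\phi=g_1$, and to $\chi_2f$ with $\phi=G$. The left side of \eqref{rob} is then
at least
\[
\int_{s_1}^T\Big(-\chi_1^2\frac{M_1}{g_1}+\omega\chi_2^2
-\dot\chi_1^2-\dot\chi_2^2\Big)f^2w .
\]
By \eqref{mid}, the bracket is positive on $(s_1,T)$. For a ball or tube
profile, $U$ is bounded and $w=O(T-s)$. A logarithmic cut-off and Fatou's lemma
then extend this lower bound to all Lipschitz $f$.
\end{proof}

\begin{proposition}\label{jacobi}
Let $u$ be the solution of $Lu=0$ which is regular at $0$ with $u(0)=1$.
\begin{enumerate}
\item On every profile, $\int_0^Tuw>0$.
\item On a ball or tube profile, let $f$ be regular at both ends, with $Lf=b$
constant and $f(T)>0$. Then $b>0$, and $f>0$ on $[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
On $[0,s_1]$ the function $g_1$ increases from $0$, the function $g_2$
decreases, and $M_1/M_2$ decreases to $0$. So there is an $s_0\in(0,s_1)$ at
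which $g_1/g_2=M_1/M_2=:\beta>0$. The function $g=g_1-\beta g_2$ has a simple
zero at $s_0$, and
\[
g<0<Lg\ \text{ on }[0,s_0),\qquad Lg<0<g\ \text{ on }(s_0,s_1].
\]
We have $w(u\dot g-\dot ug)=\int_0^su\,Lg\,w$. At a first zero of $u$ in
$(0,s_0]$, the left side would be non-positive and the right side positive.
Hence $u>0$ on $[0,s_0]$.

Next apply \eqref{gs} on $[s_0,s_1]$ with $\phi=g$. Since
$\dot g/g>\dot g_1/g_1$ at $s_1$, \eqref{rob} shows that $Q_{[s_0,T]}(f)>0$ for
all test functions with $f(s_0)=0$. So $u$ has at most one zero in $(0,T)$,
since its restriction to an interval between two zeros would have $Q=0$.

Consider a ball or tube profile. Let $v$ solve $Lv=0$ and be regular at $T$
with $v(T)=1$. For the same reason, $v>0$ on $[s_0,T]$. At $s_0$ we have
\[
w(u\dot g_2-\dot ug_2)=\int_0^{s_0}uM_2w>0,\qquad
w(v\dot g_2-\dot vg_2)=-\int_{s_0}^TvM_2w<0 .
\]
Thus $\dot u/u<\dot v/v$ at $s_0$, and the constant $W=w(u\dot v-\dot uv)$ is
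positive. We have $\frac d{ds}(v/u)=W/(wu^2)$, and this is not integrable at
$0$. So $v$ has exactly one zero $s_v$, and $s_v<s_0$.

The same formula shows that $wv\to0$ and $w\dot v\to W$ at $0$. Similarly
$wu\to0$ and $w\dot u\to-W$ at $T$. For $f$ regular at both ends, Green's
formula therefore gives
\begin{equation}\label{green}
\int_0^Tu\,Lf\,w=Wf(T),\qquad\int_0^Tv\,Lf\,w=Wf(0).
\end{equation}

(1). For a ball or tube profile, $\int_0^TuM_2w=Wg_2(T)\ge0$. For a cone
profile this integral vanishes by Lemma \ref{corner}, since $g_2=O(\xi)$ and
$\dot g_2=O(1)$. If $u$ has no zero, there is nothing to prove. If $s_u$ is its
zero, then $u\,(M_2(s_u)-M_2)\ge0$, and so
\[
M_2(s_u)\int_0^Tuw>\int_0^TuM_2w\ge0 .
\]

(2). By (1) and \eqref{green}, $b>0$. Inserting $v$ in \eqref{rob} gives
$v\dot g_1-\dot vg_1>0$ at $s_1$. Since $M_1$ decreases on $[0,s_1]$ and
$g_1(0)=0$,
\[
M_1(s_v)\int_0^{s_1}vw>\int_0^{s_1}vM_1w
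=w(v\dot g_1-\dot vg_1)\big|_{s_1}>0 .
\]
Hence $\int_0^Tvw>0$, and $f(0)>0$ by \eqref{green}. Finally,
\[
wu^2\frac d{ds}\Big(\frac fu\Big)=b\int_0^suw,\qquad
wv^2\frac d{ds}\Big(\frac fv\Big)=-b\int_s^Tvw .
\]
So $f/u$ increases on $[0,s_0]$ and $f/v$ decreases on $[s_0,T]$. This proves
$f>0$.
\end{proof}

\noindent
We now fix the end point and shoot with the mean curvature. Let
$\gamma_{\sigma,H}$ be the solution ending at $e(\sigma)$ given by Lemma
\ref{sides} or Lemma \ref{corner}. Let $I_\sigma$ be the set of $H>H_0$ for
which $0<\theta<\pi/2$ near $e(\sigma)$. This condition means $H>a(\sigma)$ if
$\sigma<\pi$ and $H<n/(\sigma-\pi)$ if $\sigma>\pi$, and it always holds if
$\sigma=\pi$. So $I_\sigma$ is an open interval, possibly empty. We follow
$\gamma_{\sigma,H}$ backwards from $e(\sigma)$ as long as $x>0$ and
$0<\theta<\pi/2$. Along the way $x$ decreases and $r$ increases.

\begin{definition}
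A value $H\in I_\sigma$ is said to be
\begin{enumerate}
\item of type 1 if $\theta$ reaches $0$ at a point with $x>0$;
\item of type 2 if $\theta$ reaches $\pi/2$ at a point with $x>0$;
\item of type 3 otherwise.
\end{enumerate}
\end{definition}

\begin{lemma}\label{types}
Types 1 and 2 are open conditions. A value $H$ is of type 3 if and only if
$\gamma_{\sigma,H}$ is a profile.
\end{lemma}

\begin{proof}
By $(*)$, $\theta$ crosses $0$ or $\pi/2$ transversally, which gives openness.
A profile is clearly of type 3. Conversely, let $H$ be of type 3, and let
$x_\infty$ be the limit of $x$. If $x_\infty=0$, then $S=O(x)$ by \eqref{flux}.
So $r$ is bounded and we have a profile.

If $x_\infty>0$, the curve has infinite length and $r\to\infty$. Since $\kappa$
is bounded and $\int C\,ds<\infty$, we get $\theta\to\pi/2$, and hence
$a(x_\infty)=H$. Put $X=x-x_\infty>0$. For large $r$, \eqref{flux} gives
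\[
\frac d{dr}(r^nC)\ge mr^nX,\qquad -\frac{dX}{dr}\ge C .
\]
On the one hand $r^nC$ increases, so $X$ is at least a positive multiple of
$r^{1-n}$. On the other hand $X$ decreases, so $C$ is at least a positive
multiple of $rX$, and $X$ decays faster than every power of $r$. This is
impossible.
\end{proof}

\begin{proposition}\label{switch}
If $H_1\in I_\sigma$ is of type 3, then all slightly larger values are of type
1 and all slightly smaller values are of type 2. Consequently, at most one
profile with $H>H_0$ ends at $e(\sigma)$.
\end{proposition}

\begin{proof}
Let the profile $\gamma=\gamma_{\sigma,H_1}$ start at $(0,\delta)$. For each $H$
near $H_1$, the solutions of Lemma \ref{sides} starting on $\{x=0\}$ foliate a
fixed neighborhood $\mathcal O$ of $(0,\delta)$. We may assume that their angle
$\Theta_H(x,r)$ lies in $(0,\pi/6)$ for $x>0$. Choose $\epsilon>0$ so small
that
\begin{itemize}
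\item $a(\epsilon)>2H_1$, and $u>0$ for $x\le\epsilon$;
\item $\mathcal O$ contains every graph over $(0,\epsilon]$ with slope at most
$1$ in absolute value which ends near $\gamma\cap\{x=\epsilon\}$.
\end{itemize}
Let $F(H)$ be the value of $\theta-\Theta_H$ at the point where
$\gamma_{\sigma,H}$ crosses $\{x=\epsilon\}$.

If $F(H)=0$, then $H$ is of type 3. Suppose that $F(H)\ne0$, and follow the
curve further. As long as $\theta\le\pi/6$, it stays in $\mathcal O$. There
$\theta-\Theta_H$ keeps its sign, and the curve is not a leaf. If $\theta$
reaches $\pi/6$, then $\kappa\le H-aS<0$ from there on, so $\theta$ keeps
growing as $x$ decreases. In either case $H$ is not of type 3, by Lemma
\ref{sides}. It follows that $H$ is of type 1 if $F(H)<0$ and of type 2 if
$F(H)>0$.

We compute $dF/dH$ at $H_1$. Let $\zeta$ be the normal speed of the family
$\gamma_{\sigma,H}$. Let $\tilde\zeta$ be the normal speed of the family of
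leaves which meet $\gamma_{\sigma,H}$ on $\{x=\epsilon\}$. Then
$L\zeta=L\tilde\zeta=-1$ and $\tilde\zeta$ is regular at $0$, while
$\zeta=O((T-s)^2)$ and $\dot\zeta=O(T-s)$.

At the point $s_\epsilon$ with $x=\epsilon$ we have $\zeta=\tilde\zeta$. Since a
normal speed $\zeta$ changes $r(x)$ at the rate $\zeta/C$, we get
$dF/dH=\dot{\tilde\zeta}-\dot\zeta$ at $s_\epsilon$. Apply Green's formula with
$u$ on $[0,s_\epsilon]$ and on $[s_\epsilon,T]$. The boundary terms at $0$ and
$T$ vanish; for a cone profile this uses Lemma \ref{corner}. By Proposition
\ref{jacobi}(1),
\begin{equation}\label{trans}
(wu)(s_\epsilon)\,\frac{dF}{dH}(H_1)=-\int_0^Tuw<0 .
\end{equation}
This proves the first assertion.

The values of type 3 thus form a closed discrete subset of $I_\sigma$. Between
two consecutive ones there would be values of type 1 and of type 2, but none of
type 3. This contradicts Lemma \ref{types} and the connectedness of an
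interval.
\end{proof}

\begin{proposition}\label{family}
Let $\mathcal D$ be the set of $\sigma$ for which a profile with $H>H_0$ ends
at $e(\sigma)$. If $\mathcal D\neq\emptyset$, then $\mathcal D$ is an interval
containing $\pi$, and the volume of $\Omega_\gamma$ is a strictly increasing
function of $\sigma\in\mathcal D$.
\end{proposition}

\begin{proof}
By \eqref{trans} and the implicit function theorem, $\mathcal D\setminus\{\pi\}$
is open, and on it the profile depends smoothly on $\sigma$. The normal speed
$f$ of this family satisfies $f(T)=1$ and $Lf=-dH/d\sigma$. By Proposition
\ref{jacobi}(2), on each component of $\mathcal D\setminus\{\pi\}$ the mean
curvature strictly decreases and the volume strictly increases.

We claim that a sequence of profiles with $H_j\ge H_0$ and $H_j$ bounded has a
subsequence converging to a profile, with convergence of the volumes and of the
end points. By Corollary \ref{basic}, the numbers $\delta_j$ are bounded and
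bounded away from zero, and the functions $r_j^2$ are uniformly Lipschitz on
$[0,\pi]$. So along a subsequence $H_j$ converges and $r_j\to r$ uniformly.

Where $r>0$ the slopes are locally bounded, so the limit solves \eqref{ode} with
$0\le\theta<\pi/2$. It is not constant: either $r(\pi/2)=0$, or Lemma \ref{drop}
applies to $r_j$. By $(*)$ it is a profile. If the end points did not converge,
there would be a compact interval in $(0,\pi)$ on which $0<r_j\to0$. By
Corollary \ref{basic}(3), $r_j^2+(r_jr_j')^2=k_j^{-2}$ is bounded away from zero
on this interval, which is incompatible with $r_j^2\to0$. The claim is proved.

Let $(\sigma_1,\sigma_2)$ be a component of $\mathcal D\cap(0,\pi)$. As
$\sigma\uparrow\sigma_2$, $H$ decreases, and $H>n/\delta\ge n/\pi>H_0$. So
$\sigma_2\in\mathcal D$, which forces $\sigma_2=\pi$.

Now let $(\sigma_1,\sigma_2)$ be a component of $\mathcal D\cap(\pi,\infty)$. As
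$\sigma\downarrow\sigma_1$, $H$ increases, and $H\le4(n+m+1)$ because
$\delta>1/4$. So $\sigma_1\in\mathcal D$, which forces $\sigma_1=\pi$.

In both cases the limit is a cone profile, and this is unique by Proposition
\ref{switch}. Hence $\mathcal D$ is an interval containing $\pi$, and the volume
is continuous at $\pi$.
\end{proof}

\section{Profiles close to a cylinder}\label{seccyl}

\noindent
We keep $\lambda_0$ fixed and no longer assume \eqref{large}. For $V>0$, let $R$
be the radius of the cylinder of volume $V$, and put
\[
\lambda=\lambda(V)=n/R^2,\qquad d=m+1 .
\]
Then $\lambda(V_2)=d$. If $\Omega_\gamma$ has volume $V$, Corollary
\ref{basic}(2) gives $\delta^2-\pi^2\le R^2\le\delta^2$. Since $H>n/\delta$, for
large $n$ we have
\begin{equation}\label{range}
\lambda\ge2\lambda_0\quad\Longrightarrow\quad H>H_0 .
\end{equation}
This section treats the range $d\le\lambda\le2\lambda_0$. In it $\delta>\pi$, so
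every profile is a tube profile.

Write $\varepsilon=1/n$, $r=R(1+\varepsilon\psi)$ and $H=n(1+\varepsilon b)/R$.
We regard $\psi$ as a function on $\Sp^d$ depending only on $x$. The equation and
the volume constraint become
\begin{equation}\label{eps}
\operatorname{div}(C\nabla\psi)+\lambda b
+\frac\lambda\varepsilon\Big(1-\frac C{1+\varepsilon\psi}\Big)=0,\qquad
\int_{\Sp^d}(1+\varepsilon\psi)^{1+1/\varepsilon}=|\Sp^d|,
\end{equation}
where $C=(1+\varepsilon|\nabla\psi|^2/\lambda)^{-1/2}$. This system for
$(\psi,b)\in C^{2,1/2}\times\R$ extends smoothly to $\varepsilon=0$, where it
reads
\begin{equation}\label{lim}
\Delta\psi+\tfrac12|\nabla\psi|^2+\lambda(\psi+b)=0,\qquad
\int_{\Sp^d}e^\psi=|\Sp^d| .
\end{equation}
The linearization in $(\psi,b)$, on functions of $x$, is Fredholm of index
zero. We call a solution non-degenerate if this linearization is invertible.

\begin{lemma}\label{limnd}
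For $\lambda\ge d$, every non-constant solution of \eqref{lim} which is
non-increasing in $x$ is non-degenerate.
\end{lemma}

\begin{proof}
The solution is a smooth function of $t=\cos x\in[-1,1]$. Its derivative
$\mu=\psi_t\ge0$ satisfies
\begin{equation}\label{mu}
(1-t^2)(\mu_{tt}+\mu\mu_t)-(d+2)t\mu_t+(\lambda-d-t\mu)\mu=0 .
\end{equation}
Regard this as a linear equation for $\mu$. Its exponents at $t=\pm1$ are $0$
and $-d/2$, so uniqueness gives $\mu>0$ on $[-1,1]$. For $\chi=(1/\mu)_t$,
equation \eqref{mu} becomes
\begin{equation}\label{chi}
(1-t^2)\chi_t=(1-t^2)\mu\chi(2\chi-1)+\big((d+2)\chi-1\big)t
+\frac{\lambda-d}\mu .
\end{equation}

We show that $0\le\chi\le1/2$. Let $t_1<t_2$ be the ends of a component of
$\{\chi<0\}$, and put $B_0=-t+(\lambda-d)/\mu$. By \eqref{chi},
$B_0(t_1)\le0\le B_0(t_2)$, and this includes the cases $t_1=-1$ and $t_2=1$.
But $(B_0)_t=-1+(\lambda-d)\chi<0$ in between, a contradiction. Similarly, on a
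component of $\{\chi>1/2\}$ the function $B_1=td/2+(\lambda-d)/\mu$ is strictly
increasing, while \eqref{chi} gives $B_1(t_1)\ge0\ge B_1(t_2)$.

Now let $(f,\tilde b)$ lie in the kernel of the linearization. Then $\phi=f_t$
solves
\[
\mathcal A\phi:=(1-t^2)(\phi_{tt}+\mu\phi_t)-(d+2)t\phi_t
+\big(\lambda-d-2t\mu+(1-t^2)\mu_t\big)\phi=0 .
\]
By \eqref{mu},
\[
\frac{\mathcal A(\mu^2)}{\mu^2}=-(\lambda-d)-(1-t^2)\mu^2\chi(1-2\chi)\le0 .
\]
This expression is not identically zero, because for $\lambda=d$ neither
$\chi\equiv0$ nor $\chi\equiv1/2$ solves \eqref{chi}. Integration by parts gives
\[
\int_{-1}^1\Big((1-t^2)\mu^4\big((\phi/\mu^2)_t\big)^2
-\frac{\mathcal A(\mu^2)}{\mu^2}\phi^2\Big)(1-t^2)^{d/2}e^\psi\,dt=0 .
\]
Hence $\phi=0$ and $f$ is constant. The linearized constraint gives $f=0$, and
then $\tilde b=0$.
\end{proof}

\begin{lemma}\label{fork}
All non-constant solutions of \eqref{eps} with $(\psi,b,\lambda,\varepsilon)$
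near $(0,0,d,0)$ are non-degenerate. For each large $n$ and for $\lambda$
slightly larger than $d$, there are profiles with $\psi\to0$ as
$\lambda\downarrow d$.
\end{lemma}

\begin{proof}
At $(\psi,b)=(0,0)$ the linearized system is $\Delta f+\lambda(f+\tilde b)=0$,
$\int f=0$, for every $\varepsilon$. For $\lambda=d$ its kernel is spanned by
$(t,0)$. We apply the Lyapunov--Schmidt reduction with
$\psi=\alpha t+O(\alpha^2)$. By the symmetry $t\mapsto-t$, the reduced equation
has the form
\[
\alpha\,\Phi(\alpha^2,\lambda,\varepsilon)=0,\qquad
\Phi(0,\lambda,\varepsilon)=\lambda-d ,
\]
with $\Phi$ smooth.

On the bifurcating branch for $\varepsilon=0$, write
$\lambda=d+\lambda_2\alpha^2+\cdots$ and $\mu=\alpha+\alpha^2\mu_1+\cdots$, where
$\mu_1$ is odd. The terms of order $\alpha^2$ in \eqref{mu} give
$\mu_1=-t/(d+2)$. Integrating the terms of order $\alpha^3$ against
$(1-t^2)^{d/2}$ gives
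\[
\int_{-1}^1\Big(\lambda_2-\frac{1-3t^2}{d+2}\Big)(1-t^2)^{d/2}\,dt=0,
\qquad\text{so}\qquad\lambda_2=\frac d{(d+2)(d+3)} .
\]
Therefore $\partial_1\Phi(0,d,0)=-\lambda_2<0$.

At a nearby solution with $\alpha\ne0$, the $\alpha$-derivative of the reduced
equation is $2\alpha^2\partial_1\Phi\ne0$. So the solution is non-degenerate.
For $\lambda$ slightly larger than $d$ there is a small solution $\alpha>0$. It
is a profile, because $\psi/\alpha$ is $C^2$-close to $\cos x$.
\end{proof}

\begin{proposition}\label{nearcyl}
Let $n$ be large. For each $\lambda\in(d,2\lambda_0]$ there is at most one
profile with the corresponding volume, and for $\lambda=d$ there is none.
\end{proposition}

\begin{proof}
By Corollary \ref{basic}(2), a profile with $d\le\lambda\le2\lambda_0$ satisfies
$r\ge R/2$ and $|\nabla\psi|\le2\pi\lambda$. The constraint forces $\psi$ to
vanish somewhere, so $\psi$ is bounded. Integration of \eqref{eps} bounds $b$.
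By elliptic estimates, these solutions form a relatively compact subset of
$C^{2,1/2}\times\R$, uniformly in $n$.

Suppose that a sequence of them converges to $\psi=0$, with $n$ fixed or not.
After normalization, a subsequence converges to a non-constant monotone
eigenfunction of $-\Delta$, whose eigenvalue is the limit of $\lambda$. Such a
function is not orthogonal to $\cos x$, so $\lambda\to d$.

It follows that for large $n$ all these profiles are non-degenerate. Otherwise
degenerate ones with $n\to\infty$ would converge to a solution of \eqref{lim}. A
non-constant limit contradicts Lemma \ref{limnd}, and the limit $\psi=0$
contradicts Lemma \ref{fork}.

Fix such an $n$. Being a profile is an open condition on solutions of
\eqref{eps}, since $\kappa\ne0$ at both ends. By $(*)$, a limit of profiles is a
profile or the cylinder, and the latter requires $\lambda\to d$. Hence the
number of profiles is finite and locally constant for
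$\lambda\in(d,2\lambda_0]$. At $\lambda=2\lambda_0$ it is at most one, by
\eqref{range} and Proposition \ref{family}.

Finally, a profile at $\lambda=d$ would persist for slightly larger $\lambda$.
Together with the profile from Lemma \ref{fork}, this would give two profiles of
the same volume.
\end{proof}

\section{Proof of the theorems}

\noindent{\it Proof of Theorem \ref{thm1}.}
The Jacobi operator of the boundary of the cylinder of volume $V$ is
$\Delta+\lambda(V)$. The function $\cos x$ has mean zero and eigenvalue $d$. So
for $V<V_2$ the cylinder is unstable, and it is not isoperimetric. By Lemma
\ref{reduce}, for each $V<V_2$ some $\Omega_\gamma$ is an isoperimetric region of
volume $V$.

In particular $\mathcal D\ne\emptyset$, by \eqref{range}. Proposition
\ref{family} provides a cone profile. Let $V_1$ be its volume. For this profile
$R\le\delta\le\pi$, so $\lambda(V_1)\ge n/\pi^2>2\lambda_0$. Thus $V_1<V_2$.

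If $\lambda(V)\ge2\lambda_0$, then by \eqref{range} and Proposition
\ref{family} only one profile has volume $V$. It is a ball, cone or tube profile
according as $V<V_1$, $V=V_1$ or $V>V_1$. If $d<\lambda(V)\le2\lambda_0$, then by
Proposition \ref{nearcyl} only one profile has volume $V$, and it is a tube
profile. No profile has volume $V_2$, so the cylinder of volume $V_2$ is
isoperimetric. In all these cases Lemma \ref{reduce} gives uniqueness.

The statements on smoothness and on the tangent cone follow from Lemmas
\ref{sides} and \ref{corner}. For a ball profile $g_1+g_2>0$, so $\Omega_\gamma$
is strictly star-shaped in normal coordinates at $(o,0)$ and is diffeomorphic to
a ball. For a tube profile, $r$ is a smooth positive non-constant function on
$\Sp^{m+1}$.

For $V>V_2$ we use a well-known scaling argument. Let $\Omega$ be isoperimetric
of volume $V$. Contract the Euclidean factor by the ratio $t<1$ with
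$t^{n+1}V=V_2$. This multiplies the perimeter of any set by at most $t^n$, and
that of a cylinder by exactly $t^n$. So the image of $\Omega$ has no more
perimeter than the cylinder of volume $V_2$. It is therefore a cylinder, and so
is $\Omega$.\qed

\medskip
\noindent{\it Proof of Theorem \ref{thm2}.}
Let $\Omega$ be an isoperimetric region of volume $V_1$ in the compact quotient.
For large $l$ the set $\Omega_{V_1}$ embeds in the quotient, so the perimeter of
$\Omega$ is at most $|\partial\Omega_{V_1}|$. The isoperimetric profile of a
closed manifold with non-negative Ricci curvature is concave \cite{R}. Hence the
mean curvature of $\partial\Omega$ lies in $[0,|\partial\Omega_{V_1}|/V_1]$.

By the monotonicity formula, $\partial\Omega$ is covered by a number of unit
balls which is bounded independently of $l$. For large $l$ and each $i$, some
slab $\{|y_i-c_i|<1\}$ therefore misses $\partial\Omega$. Its volume exceeds
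$V_1$, so it misses $\Omega$. Cutting along these $n+1$ slabs, we lift $\Omega$ to
a subset of $M$ with the same volume and perimeter. By Theorem \ref{thm1}, the
lift is congruent to $\Omega_{V_1}$, whose boundary is singular.\qed

\end{document}
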